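\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sg}{\operatorname{sg}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title[Hamilton decompositions of dense regular graphs]{An exact criterion for Hamilton decompositions and packings in dense regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $\eps>0$ and let $G$ be a $D$-regular graph on $n$ vertices, where $D\ge \eps n$ is even. We prove the following results.
\begin{itemize}
\item[(i)] [\emph{Exact criterion}] If $n$ is large, then $G$ consists of a bounded number of expanding pieces and a sparse set of exceptional edges. For every $k$, a natural necessary condition on the exceptional edges is also sufficient for $G$ to contain $k$ edge-disjoint Hamilton cycles.
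\item[(ii)] [\emph{Algorithm}] The maximum number of edge-disjoint Hamilton cycles in $G$ can be computed in polynomial time. In particular, one can decide in polynomial time whether $G$ has a Hamilton decomposition.
\end{itemize}
This settles the decomposition problem of Nash-Williams for even-regular graphs of every positive density. The range $D\ge\lfloor n/2\rfloor$, in which a decomposition always exists for large $n$, is due to Csaba, K\"uhn, Lo, Osthus and Treglown.
\end{abstract}

\maketitle

\section{Introduction}

Hamilton decompositions have been studied since the nineteenth century, when Walecki constructed them for the complete graphs of odd order. The general results obtained since then give sufficient conditions. In this paper we give a condition which is necessary and sufficient for all large regular graphs of linear degree, and we show how to test it in polynomial time.

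\subsection{Hamilton decompositions of regular graphs}

A \emph{Hamilton decomposition} of a graph is a partition of its edge set into Hamilton cycles. Nash-Williams~\cite{NW} asked which degree forces an even-regular graph to have one. For large $n$, Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT} showed that the answer is $\lfloor n/2\rfloor$. They treated graphs close to $K_{n/2,n/2}$ in~\cite{II}, and graphs close to two disjoint cliques by a separate argument. The remaining graphs are robust expanders, which had been decomposed by K\"uhn and Osthus~\cite{KO}. Granet~\cite{Gr} later decomposed bipartite robust expanders.

Below the threshold $n/2$ the obstructions become complicated. To see this, take any $D$-regular multigraph $M$ on $m\ge3$ vertices. Following Meredith~\cite{Me}, replace each vertex by a copy of $K_{D,D-1}$ and attach the edges at this vertex to distinct vertices of the larger class. The resulting $D$-regular graph has fewer than $2mD$ vertices, and it can only have a Hamilton decomposition if $M$ has one. So every obstruction for multigraphs of bounded order reappears in dense simple graphs.

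\subsection{Packing Hamilton cycles}

More generally, one can ask for the maximum number of edge-disjoint Hamilton cycles in a given graph. For graphs of minimum degree at least $n/2$, see~\cite{CKLOT,Dirac}. For dense regular graphs of smaller degree, K\"uhn, Lo, Osthus and Staden~\cite{KLOS} found a partition into `robust components' and applied it to Hamiltonicity and circumference. Building on this, Patel and Stroh~\cite{PS} gave a polynomial time algorithm which decides whether such a graph has a cycle missing at most a certain constant number of vertices. They also showed that this problem becomes NP-complete without either density or regularity. Our first result determines the optimal packing exactly.

\begin{thm}\label{alg}
For every $\eps>0$ there is a deterministic polynomial time algorithm which, given a $D$-regular graph $G$ on $n$ vertices with $D\ge\eps n$ even, computes the maximum number of edge-disjoint Hamilton cycles in $G$. In particular, it decides whether $G$ has a Hamilton decomposition.
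\end{thm}

The exponent of the running time depends on $\eps$. The algorithm returns the number of cycles rather than the cycles themselves, and we do not treat odd $D$.

\subsection{Statement of the criterion}

For a graph $\Gamma$, let $h(\Gamma)$ be the minimum of $e(S,V(\Gamma)\setminus S)/|S|$ over all non-empty $S\subseteq V(\Gamma)$ with $|S|\le |V(\Gamma)|/2$.

A \emph{paired partition} of a graph $G$ on $n$ vertices is a partition of $V(G)$ into \emph{cells}, together with an involution $A\mapsto A^*$ on the cells. We allow $A^*=A$. The sets $A\cup A^*$ are the \emph{blocks}. A \emph{core edge} is an edge joining a vertex of some cell $A$ to a vertex of $A^*$, and the \emph{defect} is the number of non-core edges. Let $G_A$ be the bipartite graph with vertex classes $\{u^+:u\in A\}$ and $\{v^-:v\in A^*\}$ in which $u^+v^-$ is an edge whenever $uv\in E(G)$. The paired partition is a \emph{$(\rho,\eta)$-framework} if
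\begin{itemize}
\item[(FR1)] its defect is at most $\eta n^2$;
\item[(FR2)] $h(G_A)\ge\rho n$ for every cell $A$.
\end{itemize}
Lemma~\ref{frame} shows that every large dense regular graph has a framework with $\eta\ll\rho$.

Let $W$ be the set of vertices incident with more than $\sqrt\eta n$ non-core edges. The \emph{exceptional graph} $X$ consists of all non-core edges and all edges inside $W$. For $L\subseteq G$ and a cell $A$, put $f_L(A):=\sum_{v\in A}(2-d_L(v))$. We call $L$
\begin{itemize}
\item \emph{balanced} if $\Delta(L)\le2$, $f_L(A)=f_L(A^*)$ for all $A$, and $f_L(A)$ is even whenever $A=A^*$;
\item \emph{traversable} if it can be extended to a Hamilton cycle of the \emph{complete} graph on $V(G)$ by adding edges which lie inside blocks.
\end{itemize}

\begin{thm}\label{crit}
Let $0<1/n\ll\eta\ll\rho\le1$ and $0\le k\le r$. Suppose that $G$ is a $2r$-regular graph on $n$ vertices with a $(\rho,\eta)$-framework. Then $G$ contains $k$ edge-disjoint Hamilton cycles if and only if $X$ has a decomposition into $r$ balanced (possibly empty) subgraphs, $k$ of which are traversable.
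\end{thm}

Thus the answer depends only on $X$ and the cell sizes. As an illustration, we deduce the following strengthening of the decomposition theorem of~\cite{II}, where $D\ge(1/2-o(1))n$ is assumed. Two disjoint copies of $K_{D,D}$ show that the constant $1/4$ cannot be lowered.

\begin{cor}\label{bip}
Let $0<1/n\ll\eta\ll\alpha\le1$ and let $D\ge(1/4+\alpha)n$ be even. If a $D$-regular graph on $n$ vertices can be made bipartite by deleting at most $\eta n^2$ edges, then it has a Hamilton decomposition.
\end{cor}

\section{Notation and tools}

\subsection{Notation}

We write $x\ll y$ if $x$ is sufficiently small in terms of $y$, and $x=y\pm z$ if $|x-y|\le z$. An event holds \emph{whp} if its probability tends to one as $n\to\infty$ with all other parameters fixed. A subgraph \emph{covers} a vertex if it has an edge at this vertex. The \emph{paths} of a graph of maximum degree at most two are its non-trivial path components. Digraphs have no loops or parallel edges, but may have cycles of length two. In a bipartite graph, $\sg(v)$ equals $1$ on the first vertex class and $-1$ on the second.

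\subsection{Edge expansion}

\begin{prop}\label{exp}
Let $\Gamma$ have at most $2n$ vertices and let $h(\Gamma)\ge h>0$.
\begin{itemize}
\item[(i)] Deleting at most $x$ vertices and at most $y$ edges at each vertex leaves a graph $\Gamma'$ with $h(\Gamma')\ge h-x-y$.
\item[(ii)] Adding at most $h/4$ vertices, each with at least $h$ neighbours in $V(\Gamma)$, gives a graph $\Gamma'$ with $h(\Gamma')\ge h/2$.
\item[(iii)] Let $h=\Omega(n)$. Suppose that each edge is kept with probability at least $p>0$, and that the edges fall into independent groups of size at most two. Then whp the resulting graph $\Gamma'$ has $h(\Gamma')\ge ph/2$.
\item[(iv)] If $\Gamma$ is bipartite and $b:V(\Gamma)\to[-\mu h,\mu h]$ has the same sum on both classes, then there is $x:E(\Gamma)\to[-\mu,\mu]$ with $\sum_{e\ni v}x(e)=b(v)$ for all $v$.
\item[(v)] If the integers $b(v)\in[-h,h]$ sum to zero and $b(v)\equiv d(v)\pmod 2$, then $\Gamma$ has an orientation with $d^+(v)-d^-(v)=b(v)$ for all $v$.
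\item[(vi)] If $\Gamma$ is bipartite and $y:V(\Gamma)\to\mathbb R$, then
$$\sum_{uv\in E(\Gamma)}|y(u)+y(v)|\ge h\min_{z\in\mathbb R}\sum_v|y(v)-z\sg(v)|.$$
\end{itemize}
\end{prop}

\begin{proof}
Part (i) is immediate. For (ii), let $S$ be a side of a cut which contains at most half of $V(\Gamma)$. If at least half of $S$ lies in $V(\Gamma)$, then the cut has at least $h|S|/2$ edges. Otherwise $|S|\le h/2$, and the same bound holds as all degrees are at least $h$. In (iii), a given set $S$ fails with probability $e^{-\Omega(n|S|)}$ by Hoeffding's inequality, so a union bound applies.

Suppose that $b':V(\Gamma)\to[-\mu h,\mu h]$ sums to zero. Then its sum over any set $S$ is at most $\mu e(S,V(\Gamma)\setminus S)$. So there is a flow with net outflows $b'$ which sends at most $\mu$ along each edge. Taking $b'=b\cdot\sg$ gives (iv). Taking $b'=b$ and $\mu=1$ gives a fractional orientation with outdegrees $(d(v)+b(v))/2$, and (v) follows from the integrality of flows. For (vi), let $z$ be a median of $y\cdot\sg$ and integrate the cut bound over the level sets of this function.
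\end{proof}

\begin{lemma}\label{sample}
For every $\rho>0$ there is $\sigma>0$ such that the following holds for each fixed $0<\delta\le1$. Let $\Gamma$ be bipartite with at most $n$ vertices in each class and $h(\Gamma)\ge\rho n$. Partition $V(\Gamma)$ into groups of size at most two and keep each group independently with probability $\delta$. Then whp the induced subgraph $\Gamma'$ has $h(\Gamma')\ge\sigma\delta n$.
\end{lemma}

\begin{proof}
We use Cheeger's inequality $\Phi^2/2\le1-\mu_2\le2\Phi$, where $\Phi$ is the conductance and $\mu_2$ is the second eigenvalue of the random walk matrix (see~\cite{Ch}). Let $M$ be this matrix for $\Gamma$. Its spectrum is symmetric, $\Phi\ge\rho$ and $\operatorname{tr}M^2\le2/\rho$. So $\operatorname{tr}M^{2\ell}\le5/2$ for some $\ell=\ell(\rho)$.

This trace is the sum, over all closed walks of length $2\ell$, of the product of the reciprocal degrees. Walks which visit a group twice contribute $O(1/n)$, and so do the walks through any given group. By the bounded differences inequality, whp the surviving walks contribute $\delta^{2\ell}\operatorname{tr}M^{2\ell}+o(1)$. Also, whp all degrees are multiplied by $\delta+o(1)$. So the corresponding trace for $\Gamma'$ is at most $3$, and its second eigenvalue is at most $2^{-1/(2\ell)}$. As $\Gamma'$ has minimum degree at least $\delta\rho n/2$, Cheeger's inequality gives the result.
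\end{proof}

\subsection{Hamilton cycles in expanding digraphs}

A \emph{block digraph} $F$ has vertex set $A\cup A^*$, where either $A=A^*$, or these sets are disjoint and every edge goes between them. We define $F_A$ and $F_{A^*}$ as before, with $u^+v^-$ representing an edge directed from $u$ to $v$. The next result is due to K\"uhn and Osthus~\cite[Theorem 1.2]{KO} if $A=A^*$, and to Granet~\cite[Theorem 1.6]{Gr} otherwise. It is the only deep result that we use.

\begin{thm}\label{black}
For every $\xi>0$ there is $\tau>0$ such that the following holds for all $0<\nu\le\tau$ and all sufficiently large $N$. Let $F$ be a regular block digraph of degree at least $\xi N$, where $|A|=|A^*|=N$. Suppose that for every subset $S$ of $A$ or of $A^*$ with $\tau N\le|S|\le(1-\tau)N$, at least $|S|+\nu N$ vertices have at least $\nu N$ inneighbours in $S$. Then $F$ has a Hamilton decomposition.
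\end{thm}

A block digraph $F$ is \emph{$(\sigma,\kappa,d)$-good} if all its in- and outdegrees are $(1\pm\kappa)d$ and $h(F_A),h(F_{A^*})\ge\sigma d$.

\begin{lemma}\label{ham}
Let $0<1/n\ll\xi,\kappa$ and $\kappa\ll\sigma\le1$. Let $F$ be $(\sigma,\kappa,d)$-good, with at most $n$ vertices and $d\ge\xi n$.
\begin{itemize}
\item[(i)] Every vertex can reach every other by a path of length at most $6/(\sigma\xi)+2$.
\item[(ii)] If $F$ is $d$-regular, then it has a Hamilton decomposition.
\item[(iii)] If $|A|=|A^*|$, then $F$ has a Hamilton cycle.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $S$ contain at most half of the vertices. At least $\sigma d|S|$ edges join $S$ to its complement, and the numbers in the two directions differ by at most $2\kappa d|S|$. So $S$ has at least $\sigma d/3$ outneighbours and at least $\sigma d/3$ inneighbours outside $S$. Now grow an out-ball and an in-ball until each contains more than half of the vertices.

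(ii) Let $S$ be as in Theorem~\ref{black}, and let $R$ be the set of vertices with at least $\nu N$ inneighbours in $S$. At most $\nu N^2$ edges go from $S$ to vertices outside $R$. By regularity, the cut defined by $\{u^+:u\in S\}\cup\{v^-:v\in R\}$ therefore has at most $d(|R|-|S|)+2\nu N^2$ edges. It also has at least $\sigma d\tau N$ edges. So $|R|\ge|S|+\nu N$ if $\nu\ll\sigma,\tau,\xi$, and Theorem~\ref{black} applies.

(iii) Let $\mu:=\sigma/8$ and $d':=\lceil(1-\mu)d\rceil$. Apply Proposition~\ref{exp}(iv) to $F_A$ with $b(v):=(1-\mu)d(v)-d'$. The weights $\mu+x(e)\in[0,1]$ sum to $d(v)-d'$ at each $v$, so $F_A$ has a subgraph with these degrees. Delete it, and do the same for $F_{A^*}$ if $A^*\ne A$. By Proposition~\ref{exp}(i), part (ii) applies to the remaining $d'$-regular digraph.
\end{proof}

\section{Overview of the proofs of Theorems~\ref{alg} and~\ref{crit}}

We regard a decomposition into $2$-factors as an edge-colouring with $r$ colours. Balanced path systems, localization and fictive edges are ideas from~\cite{CKLOT,II}. The use of Euler tours to link robust components comes from~\cite{KLOS}.

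Theorem~\ref{black} gives no control over which edges end up in the same cycle, whereas each of our cycles must contain its own exceptional edges. To get round this, we divide the colours into a bounded number of \emph{batches}. We extend the path systems of one batch until they all cover the same small vertex set and have the same endvertices. The colours of the batch are then interchangeable. Next we split all the unused edges \emph{exactly} into regular expanders, one for each batch and block, and apply Theorem~\ref{black} to each. This is done in Sections~\ref{sec:split} and~\ref{sec:ext}.

For this to work, the exceptional edges of a batch must cover few vertices. So in Section~\ref{sec:temp} we reduce the given colouring of $X$ to a \emph{template}, which records only a bounded amount of information about each colour. In Section~\ref{sec:loc} we construct a localized colouring from any template. The algorithm finds a framework (Section~\ref{sec:frame}) and then searches for a template (Section~\ref{sec:alg}).

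\section{Finding a framework}\label{sec:frame}

The next lemma is a version of the partition results in~\cite{KLOS,PS}. We include a short proof, which uses the exhaustive sampling method of Arora, Karger and Karpinski~\cite{AKK}.

\begin{lemma}\label{frame}
Let $\eps>0$ and $f:(0,1]\to(0,1]$. There are finitely many pairs $(\rho,\eta)$ with $\eta\le f(\rho)$ and a polynomial time algorithm which, given a sufficiently large $D$-regular graph $G$ on $n$ vertices with $D\ge\eps n$, returns one of these pairs and a $(\rho,\eta)$-framework of $G$.
\end{lemma}

\begin{proof}
Call a paired partition \emph{coarse} if all its cells have size at least $\eps n/2$. It then has at most $m_0:=\lfloor2/\eps\rfloor$ cells. Choose $\beta_1\ll\rho_1\ll\beta_2\ll\dots\ll\rho_{m_0}\ll\beta_{m_0+1}\ll\eps$ such that $\eta_m:=3\beta_m^{1/4}\le f(\rho_m)$. By considering the average number of core edges at a vertex, we see the following.
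\begin{itemize}
\item[$(*)$] If the defect is at most $\beta n^2$, where $\beta\ll\eps$, and $|A|\ge\sqrt\beta n$, then $|A|,|A^*|\ge0.9\eps n$.
\end{itemize}

Let $N$ be a large constant. Consider any $m\le m_0$, any involution $*$ on $[m]$ and any sequence of $N$ vertices with labels from $[m]$. Form a \emph{candidate} by putting each vertex into a cell $i$ for which it has the most neighbours labelled $i^*$ in the sequence. There are polynomially many candidates.

Suppose that some coarse partition with $m$ cells has defect at most $\beta_mn^2$. All but $8\beta_mn/\eps$ vertices have at least $3D/4$ core edges. So a random, correctly labelled sequence misplaces at most $9\beta_mn/\eps$ vertices in expectation. By $(*)$, some candidate is then coarse, has $m$ cells and has defect at most $\sqrt{\beta_m}n^2$. The algorithm takes a candidate with these three properties for which $m$ is maximal; one exists for $m=1$. Thus no coarse partition with more than $m$ cells has defect at most $\beta_{m+1}n^2$.

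Put $\rho:=\rho_m$ and $\eta:=\eta_m$. Simultaneously move each vertex with more than $\beta_m^{1/4}n$ non-core edges to a cell $A$ such that it has at least $D/m$ neighbours in $A^*$. At most $2\beta_m^{1/4}n$ vertices move. So now (FR1) holds and every vertex has at least $D/(2m)$ core edges.

Suppose that $S=\{u^+:u\in P\}\cup\{v^-:v\in Q\}$ shows that $h(G_A)<\rho n$. By the degree bound, $|S|\ge D/(4m)$. If $A\neq A^*$, replace these cells by the pairs $P,Q$ and $A\setminus P,A^*\setminus Q$. If $A=A^*$, replace it by the pair $P\setminus Q,Q\setminus P$ and the self-paired cells $P\cap Q$ and $A\setminus(P\cup Q)$. Every new non-core edge corresponds to an edge of the cut, so the defect is at most $2\rho n^2$.

In the first case, all four new cells have size at least $0.9\eps n$ by $(*)$. In the second case at least two do, since both $P\cup Q$ and $A\setminus(P\cap Q)$ have size at least $|S|/2$. Any other new cells have size at most $\sqrt{2\rho}n$ and are paired among themselves. Merge them into any large cell. We obtain a coarse partition with more than $m$ cells and defect at most $\beta_{m+1}n^2$, a contradiction. So (FR2) holds.
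\end{proof}

\section{Templates}\label{sec:temp}

\subsection{The set-up}\label{setup}

From now on, $G$, $r$, $k$ and the framework are as in Theorem~\ref{crit}. There are at most $1/\rho$ cells, and
$$\rho n/2\le r\le n/2,\qquad |W|\le2\sqrt\eta n,\qquad e(X)\le3\eta n^2.$$
Let $X^+$ consist of $X$ and all edges meeting $W$. Every vertex outside $W$ has degree at most $3\sqrt\eta n$ in $X^+$. The edges at $w\in W$ which do not lie in $X$ form the \emph{core star} of $w$. It has at least $\rho n/2$ edges and its leaves lie outside $W$.

The \emph{sort} of a vertex records its cell and whether it lies in $W$. The \emph{type} of an edge of $X$ is the unordered pair of sorts of its ends. There are $m\le3/\rho^2$ types. Choose constants with integer reciprocals $1/\theta$ and integers $b,K,C,a,t$ such that
\begin{equation}\label{hier}
1/n\ll\eta\ll1/b\ll1/K\ll1/C\ll1/a\ll\theta\ll1/t\ll\lambda\ll\rho
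\end{equation}
and such that each type is either \emph{scarce}, with at most $an$ edges, or \emph{abundant}, with at least $bn$ edges. To do so, fix in advance $m+1$ choices of $(a,C,K,b)$ with disjoint intervals $[a,b]$. One of them works for $G$.

Let $H$ be the set of vertices incident with at least $\theta^3n$ edges of scarce types. Then $H\subseteq W$ and $|H|\le a^2$. An edge of $X$ is \emph{rigid} if its type is scarce or it lies inside $H$, and \emph{flexible} otherwise. There are at most $a^2r$ rigid edges. For each abundant type $\tau$, let $Y_\tau$ be the set of flexible edges of type $\tau$, so $|Y_\tau|\ge bn/2$. Let $\cP$ be the partition of $V(G)$ obtained from the blocks by merging any two that are joined by an abundant type.

For a partition $\mathcal Q$ of $V(G)$, define \emph{$\mathcal Q$-traversable} by using the parts of $\mathcal Q$ in place of the blocks. If $\Delta(L)\le2$, let $L/\mathcal Q$ be the multigraph on $\mathcal Q$ which has, for each path of $L$, an edge or loop joining the parts that contain its ends.

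\begin{prop}\label{euler}
Suppose that each part of $\mathcal Q$ contains a vertex not covered by $L$. Then $L$ is $\mathcal Q$-traversable if and only if $L$ is a linear forest and $L/\mathcal Q$ is connected with all degrees even.
\end{prop}

\begin{proof}
A Hamilton cycle as in the definition gives an Euler tour of $L/\mathcal Q$ which visits every part. Conversely, join up the paths along an Euler tour and insert the uncovered vertices of each part during one visit to it.
\end{proof}

A \emph{template} consists of a decomposition of the rigid edges into graphs $R_1,\dots,R_r$, together with integers $q_{c,\tau}\ge0$ such that $\sum_{c}q_{c,\tau}=|Y_\tau|$ for each abundant $\tau$. We require the following for all $c\le r$.
\begin{itemize}
\item[(T1)] $\Delta(R_c)\le2$, and the conditions on the numbers $f_L(A)$ in the definition of `balanced' hold if $L$ consists of $R_c$ and $q_{c,\tau}$ further edges of each abundant type $\tau$.
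\item[(T2)] If $c\le k$, then $R_c$ is $\cP$-traversable.
\item[(T3)] $e(R_c)\le C$ and $q_{c,\tau}=|Y_\tau|/r\pm C$ for all abundant $\tau$.
\end{itemize}

\subsection{Finding a template}

\begin{lemma}\label{extract}
If $X$ has a decomposition as in Theorem~\ref{crit}, then there is a template.
\end{lemma}

\begin{proof}
Keeping the rigid edges of each subgraph and counting its flexible edges, we obtain data satisfying (T1) and (T2). Among all such data, minimize first $\sum_c e(R_c)^2$ and then $\sum_{c,\tau}q_{c,\tau}^2$.

Let $z_c$ be the vector which lists the number of edges of each type in $R_c$ (its \emph{rigid coordinates}) and the numbers $q_{c,\tau}$. By (T1), every difference $z_c-z_{c'}$ lies in the lattice of integer vectors which represent equally many edge-ends in $A$ and in $A^*$ for each cell $A$. By Gordan's lemma, the lattice vectors in any closed orthant form a finitely generated monoid. So $z_c-z_{c'}$ is a non-negative integer combination of generators $g$ from its own orthant. The number of generators and their norms are bounded in terms of $\rho$. Replacing $z_c,z_{c'}$ by $z_c-2g,z_{c'}+2g$ preserves both the equations and the parity conditions in (T1).

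Suppose that $e(R_c)>a^4$, and choose $c'$ with $e(R_{c'})\le a^2$. Some generator $g$ with a positive rigid coordinate has coefficient greater than $a^3$. As $R_{c'}$ is small, $g$ has no negative rigid coordinate. For each rigid coordinate $g_\tau$, we move $2g_\tau$ edges of type $\tau$ from $R_c$ to $R_{c'}$, two at a time. At each step, $R_c$ contains three disjoint edges of type $\tau$ which avoid all vertices currently covered by $R_{c'}$. If $c>k$, move any two of them. If $c\le k$, consider a Hamilton cycle witnessing (T2). It traverses two of the three edges as $x_1y_1$ and $x_2y_2$, where $x_1,x_2$ have the same sort. Move these two. Replacing them in the cycle by $x_1x_2$ and $y_1y_2$ shows that (T2) still holds for $c$. By Proposition~\ref{euler}, it also still holds for $c'$. Adjust the remaining coordinates by $2g$ as well. This decreases $\sum_c e(R_c)^2$, a contradiction.

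So $e(R_c)\le a^4$ for all $c$. Now suppose that $q_{c,\tau}-q_{c',\tau}>C$. Then some generator $g\neq0$ has coefficient greater than $a^4$, so all its rigid coordinates vanish. Transferring $2g$ decreases $\sum_{c,\tau} q_{c,\tau}^2$, again a contradiction. Thus (T3) holds.
\end{proof}

\section{Constructing the localized path systems}\label{sec:loc}

\begin{lemma}\label{loc}
Suppose that there is a template. Then there are a decomposition of $X^+$ into $L_1,\dots,L_r$ and a partition of $[r]$ into $K$ batches, whose sizes differ by at most one, such that the following hold.
\begin{itemize}
\item[(L1)] Each $L_c$ is balanced and has at most $\eta^{1/3}n$ edges. If $c\le k$, then $L_c$ is traversable.
\item[(L2)] Let $Z_j$ be the set of vertices outside $W$ which are covered by some $L_c$ in batch $j$. Then $|Z_j|\le\lambda n$, and every vertex lies in at most $\lambda K$ of the sets $Z_j$.
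\end{itemize}
\end{lemma}

\begin{proof}
Give colour $c$ to $R_c$. We will colour the remaining edges of $X^+$ so that colour $c$ receives exactly $q_{c,\tau}$ edges of each $Y_\tau$. It then has at most $C+\sum_\tau q_{c,\tau}+2|W|\le\eta^{1/3}n$ edges at all times.

Each $w\in W$ has two \emph{slots} of each colour, and each coloured edge at $w$ fills one. The number of free slots at $w$ equals the number of uncoloured edges at $w$. We will use the following observation.
\begin{itemize}
\item[$(\dagger)$] Given at least $\theta^2n$ uncoloured edges from $w$ to $V(G)\setminus W$ and equally many free slots at $w$, we can assign the edges to the slots so that no leaf is already covered in its new colour.
\end{itemize}
Indeed, each leaf excludes at most $6\sqrt\eta n$ slots and each slot excludes at most $2\eta^{1/3}n$ leaves, so Hall's theorem applies.

\step{Step 1: Links and the edges at $H$.}
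For each colour $c$ and each abundant $\tau$, give colour $c$ to an uncoloured edge of $Y_\tau$, called a \emph{link}. Choose it to avoid $H$, the vertices covered in colour $c$ and the vertices which already lie in at least $\theta^3n$ links. This is possible, as at most $5C$ vertices are to be avoided.

Next, give each flexible edge $wv$ with $w\in H$ a colour in which $w$ has a free slot and $v$ is not covered. The core star of $w$ is still uncoloured, so at least $\rho n/4$ colours have a free slot at $w$, while $v$ is covered in at most $3\theta^3n$ colours. Then colour the core stars of the vertices in $H$ using $(\dagger)$.

Call the edges coloured so far \emph{early}. Each colour has at most $2C$ early edges, and each vertex outside $H$ lies in at most $3\theta^3n$ of them.

\step{Step 2: Reserving colours for the big stars.}
Let $B:=\binom t3$ and $N:=\theta^{-3}$. Split the colours as evenly as possible into $BN$ \emph{groups} $(T,i)$, where $T$ is a $3$-subset of $[t]$ and $i\in[N]$. The groups with a given $T$ form the \emph{band} $T$.

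For $w\in W\setminus H$ and a cell $A$, consider the set $S$ of uncoloured flexible edges from $w$ to $A\setminus W$. Call $S$ a \emph{big star} if $|S|\ge\theta n$. In this case put
$$N_S:=\left\lfloor\frac{(1-\theta)N|S|}{2r(1-3/t)}\right\rfloor,\qquad p_S:=2r(1-3/t)\frac{N_S}{N}.$$
Then $(1-2\theta)|S|\le p_S\le(1-\theta)|S|$. Because of the core star, the numbers $N_S$ at $w$ sum to at most $(1-\rho/4)N$. Set aside $\lfloor p_S\rfloor$ edges of each big star. The \emph{pool} $P_\tau$ consists of all other uncoloured edges of $Y_\tau$.

Independently give each vertex $v$ a uniformly random label $\ell(v)\in[t]$. Say that $v$ is \emph{open} in band $T$ if $\ell(v)\in T$. Independently for each $w\in W\setminus H$, choose uniformly random disjoint sets $I_S\subseteq[N]$ with $|I_S|=N_S$, one for each big star $S$ at $w$. \emph{Reserve} for $S$ those colours which do not cover $w$ and which lie in a group $(T,i)$ with $\ell(w)\notin T$ and $i\in I_S$.

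If $r_S$ colours are reserved for $S$, then $2r_S=p_S\pm7\theta^3n$. Move edges into or out of the pools so that exactly $2r_S$ edges of each $S$ are set aside. As each colour covers at most $4C$ vertices, at most $5Cn$ edges move in total. Now $|P_\tau|\ge\theta|Y_\tau|/2$, and the union of the pools has maximum degree at most $\sqrt\theta n$.

Obtain $q'_{c,\tau}$ from $q_{c,\tau}$ by subtracting the number of early edges of $Y_\tau$ in colour $c$, and subtracting $2$ for each big star of type $\tau$ for which $c$ is reserved. Then $\sum_cq'_{c,\tau}=|P_\tau|$. We claim that with positive probability the following hold for all $c$ and $\tau$.
\begin{itemize}
\item[(a)] $q'_{c,\tau}=(1\pm\theta)|P_\tau|/r$.
\item[(b)] For each $I\subseteq[t]$ with $|I|\in\{1,2\}$, the number of edges in $P_\tau$ whose set of end labels is $I$ equals $(|I|/t^2\pm\theta)|P_\tau|$.
\item[(c)] Each label is used on at most $2n/t$ vertices.
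\end{itemize}
To see (a), fix $(T,i)$ and count the big stars $S$ of type $\tau$ with $i\in I_S$ whose centre is not open in $T$. There is at most one star of type $\tau$ at each centre, so this count is a sum of independent indicators. Its mean does not depend on $(T,i)$ and is at most $|Y_\tau|/r$. By Chebyshev's inequality, it deviates by more than $\theta^3|Y_\tau|/r$ with probability at most $\theta^{-6}/b$. If there is no such deviation, then by (T3) all the $q'_{c,\tau}$ lie within $3\theta^3|Y_\tau|/r$ of a common value, and (a) follows. Before edges were moved, the count in (b) had variance at most $2n|Y_\tau|$, so Chebyshev's inequality applies here too. Finally, (c) holds whp. The claim follows from a union bound and \eqref{hier}.

\step{Step 3: Colouring the pools.}
We first distribute $P_\tau$ among the bands so that both ends of each edge are open in its band, and band $T$ receives exactly the sum of the $q'_{c,\tau}$ over its colours. If there were no error terms in (a), (b) and the band sizes, we could split the edges with label set $I$ fractionally and equally among the bands $T\supseteq I$. Each share would be at least $|P_\tau|/t^4$. The inclusion graph between the sets $I$ and $T$ is connected and $\theta\ll1/t$. So the errors can be corrected along a spanning tree of this graph, keeping all shares positive. The integrality of flows then gives the required distribution.

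Now treat the types in increasing order of $|P_\tau|$. Colour the edges of $P_\tau$ with colours from their bands, using each colour $c$ exactly $q'_{c,\tau}$ times. By (a), each colour now has at most $3m|P_\tau|/r$ edges. Suppose that $e\in P_\tau$ meets another edge of its colour $c$. At most $6m\sqrt\theta n|P_\tau|/r$ edges of $P_\tau$ meet a vertex covered in colour $c$. At most $8\sqrt\theta n|P_\tau|/r$ have a colour which covers an end of $e$. The band of $e$ contains at least $|P_\tau|/(2B)$ edges of $P_\tau$, so one of them is of neither kind. Exchanging its colour with that of $e$ reduces the number of conflicts. So we may assume that no pool edge meets another edge of its colour. The reserved slots are still free, since they lie in bands where their vertex is not open.

\step{Step 4: Colouring the stars.}
It remains to colour, for each $w\in W\setminus H$, the core star and the edges set aside from the big stars. Give each big star both slots of its reserved colours, and give all other free slots at $w$ to the core star. Each of these stars now has as many slots as uncoloured edges.

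In every band, such a star has either no slots or at least $\theta^2n$. The numbers for two bands in which $w$ is not open differ by at most $14\theta^3n$. The bands in which $w$ is open form a $3/t$-fraction of all bands. They contain no slots of a big star and at most $4n/t$ slots of the core star. Number the bands from $1$ to $B$. It follows that the first $i$ bands contain a fraction $i/B\pm t^{-1/2}/2$ of the slots of each star.

Give each vertex an independent uniformly random position $x(v)\in[0,1]$. Sort the leaves of each star by position, and hand them to the bands $1,\dots,B$ in this order according to the numbers of slots. By the Chernoff bound, whp every leaf $v$ handed to band $i$ has $x(v)=i/B\pm t^{-1/2}$. Apply $(\dagger)$ to each star in each band. This completes the colouring. Let $L_c$ be the graph formed by colour $c$.

The graph $L_c$ is balanced by (T1), since its edges outside $X$ are core edges. Let $c\le k$. Then $L_c$ arises from $R_c$ by repeatedly adding an edge which lies inside a part of $\cP$ and has an uncovered end. So $L_c$ is a linear forest and $L_c/\cP$ is connected. The links were extended by core edges only, so their paths connect the blocks within each part of $\cP$. As $L_c$ is balanced, each block contains an even number of ends of its paths. Now (L1) follows from Proposition~\ref{euler}.

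\step{Step 5: Choosing the batches.}
If the $i$th band is $T$, let $Z'_i$ be the set of all $v$ with $\ell(v)\in T$ or $x(v)=i/B\pm t^{-1/2}$. Apart from the early edges, all edges in this band lie inside $Z'_i\cup W$. Whp each $Z'_i$ has size at most $3t^{-1/2}n$, so we may assume that the positions were chosen in this way. Each vertex lies in at most $3t^{-1/2}B$ of these sets.

Greedily partition $V(G)\setminus W$ into $8Ct$ classes, each of which meets at most $r/t$ early edges. The \emph{signature} of a colour consists of its band and the set of classes met by its early edges. List the colours by band, keeping equal signatures together, and cut the list as evenly as possible into $K$ batches. A batch meets at most two bands, so $|Z_j|\le6t^{-1/2}n+4C\lceil r/K\rceil\le\lambda n$. At most $B2^{8Ct}$ batches contain more than one signature. For a given $v\notin W$, at most $4t^{-1/2}r$ colours have a signature which allows them to cover $v$. So $v$ lies in at most $5t^{-1/2}K+B2^{8Ct}\le\lambda K$ of the $Z_j$. This proves (L2).
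\end{proof}

\section{Splitting an expander into regular subgraphs}\label{sec:split}

The next lemma splits a bipartite expander into regular expanders with prescribed vertex sets. It does not use the set-up of Section~\ref{setup}.

\begin{lemma}\label{split}
Let $0<1/n\ll1/K\ll\delta\ll\rho\le1$. Let $\Gamma$ be bipartite with at most $n$ vertices in each class and $h(\Gamma)\ge\rho n$. Let $V_1,\dots,V_K\subseteq V(\Gamma)$, let $s_1,\dots,s_K\in\{s,s+1\}$ be integers, and put $J(v):=\{j:v\in V_j\}$. Suppose that
\begin{itemize}
\item[(a)] each $V_j$ omits at most $\delta n$ vertices and has equally many vertices in the two classes;
\item[(b)] $|J(v)|\ge(1-\delta)K$ and $d(v)=\sum_{j\in J(v)}s_j$ for all $v$.
\end{itemize}
Then $\Gamma$ has a decomposition into $\Gamma_1,\dots,\Gamma_K$, where $\Gamma_j$ is an $s_j$-regular graph on $V_j$ with $h(\Gamma_j)\ge\rho n/(10K^2)$.
\end{lemma}

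\begin{proof}
For $e=uv$, put $J(e):=J(u)\cap J(v)$. Note that $s\ge\rho n/K-1$.

\step{Step 1: A fractional solution.}
We first find weights $x_{e,j}\ge1/(2|J(e)|)$, for $j\in J(e)$, such that $\sum_jx_{e,j}=1$ for all $e$ and $\sum_{e\ni v}x_{e,j}=s_j$ for all $v\in V_j$. Given reals $y_{v,j}$, for $v\in V_j$, put $z_{uv,j}:=y_{u,j}+y_{v,j}$ and let $\bar z_e$ be the average of $z_{e,j}$ over $j\in J(e)$. By the separating hyperplane theorem, it suffices to show that we always have
$$\Phi(y):=\sum_e\frac12\Big(\bar z_e+\max_{j\in J(e)}z_{e,j}\Big)-\sum_{v,j}s_jy_{v,j}\ge0 .$$

By (b), $\Phi$ does not change if we fix $v$ and add a constant to all $y_{v,j}$. By (a), it does not change if we fix $j$ and add the same multiple of $\sg(v)$ to all $y_{v,j}$. Using these operations, arrange that
\begin{equation}\label{centre}
\sum_{j\in J(v)}s_jy_{v,j}=0\quad\text{for all }v,
\end{equation}
and that $Y:=\sum_{v,j}|y_{v,j}|$ is minimal subject to this. Restoring \eqref{centre} by the first operation at most triples the $\ell_1$-norm of a vector. So the second operation cannot reduce the norm of $y$ below $Y/3$. As $h(\Gamma[V_j])\ge\rho n/2$, Proposition~\ref{exp}(vi) gives
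$$\sum_{e,j}|z_{e,j}|\ge\rho nY/6.$$

On the other hand, for $e=uv$ it follows from \eqref{centre} that
$$\Big|\sum_{j\in J(e)}y_{u,j}\Big|\le\sum_{j\in J(u)\setminus J(v)}|y_{u,j}|+\frac1s\sum_{j\in J(u)}|y_{u,j}|.$$
When we sum over the neighbours $v$ of $u$, each $|y_{u,j}|$ gets a coefficient of at most $\delta n+n/s\le2\delta n$. Since $|J(e)|\ge K/2$, we obtain $\sum_e|\bar z_e|\le4\delta nY/K$. The maximum of a list of numbers exceeds their average by at least half of their mean absolute deviation. Hence
$$\Phi(y)\ge\frac1{4K}\sum_{e,j}|z_{e,j}|-2\sum_e|\bar z_e|\ge\Big(\frac{\rho}{24}-8\delta\Big)\frac{nY}{K}\ge0.$$

\step{Step 2: Rounding.}
Independently put each edge $e$ into $\Gamma_j$ with probability $x_{e,j}$, and give it a uniformly random \emph{tag} in $\{0,\dots,K\}$. Each permitted combination of graph and tag has probability at least $1/(2K(K+1))$. Whp all degrees in $\Gamma_j$ are $s_j\pm n^{2/3}$. We will never move an edge with tag $0$, so Proposition~\ref{exp}(iii) will give the bound on $h(\Gamma_j)$.

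First we correct all degrees at the vertices $v\notin V_K$. The errors at $v$ sum to zero. If $v$ has a surplus in $\Gamma_j$ and a deficit in $\Gamma_{j'}$, move an edge $vw$ with tag $K$ and $w\in V_j\cap V_{j'}\cap V_K$ from $\Gamma_j$ to $\Gamma_{j'}$. Whp there are always $\Omega(n)$ choices. We make $O(n^{5/3})$ moves, so we can use each $w$ at most $n^{3/4}$ times.

Now fix $j<K$. The errors in $\Gamma_j$ are at most $2n^{3/4}$ and vanish outside $V_j\cap V_K$. By (a), they have the same sum on both classes. Consider the edges of $\Gamma[V_j\cap V_K]$ with tag $j$. Direct those in $\Gamma_K$ from the first class to the second, and those in $\Gamma_j$ the other way. As in Proposition~\ref{exp}(iii), whp every cut whose smaller side is $S$ has $\Omega(n|S|)$ of these edges in each direction. So there is a $0/1$-flow whose net outflow at each $v$ is $\sg(v)(s_j-d_{\Gamma_j}(v))$. Exchanging its edges between $\Gamma_j$ and $\Gamma_K$ makes $\Gamma_j$ regular of degree $s_j$. Once this is done for all $j<K$, the graph $\Gamma_K$ is $s_K$-regular by (b).
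\end{proof}

\section{Extending the path systems into Hamilton cycles}\label{sec:ext}

\begin{lemma}\label{extend}
Suppose that $X^+$ has a decomposition into $L_1,\dots,L_r$ as in Lemma~\ref{loc}. Then $G$ has a decomposition into $2$-factors $C_c\supseteq L_c$ such that $C_1,\dots,C_k$ are Hamilton cycles.
\end{lemma}

\begin{proof}
Let $V':=V(G)\setminus W$ and let $s_j$ be the size of batch $j$. Let $\sigma\le\rho/4$ be given by Lemma~\ref{sample} for $\rho/10$. Choose $\delta$ with $\lambda\ll\delta\ll\sigma$ and $\delta K\in\mathbb N$. Note that every vertex of $W$ has degree two in every $L_c$.

\step{Step 1: Orienting $G$.}
Orient the paths and cycles of each $L_c$ so that equally many paths start and finish in each block. This is possible since every block contains an even number of ends. For $c\le k$, follow an Euler tour given by Proposition~\ref{euler}. Let $f^+(A)$ and $f^-(A)$ count the vertices of $A$ which have no outedge and no inedge in $L_c$, respectively. By balancedness and the choice of orientation,
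$$f^+(A)+f^-(A)=f^+(A^*)+f^-(A^*),\qquad f^+(A)+f^+(A^*)=f^-(A)+f^-(A^*).$$
Hence
\begin{equation}\label{dirbal}
f^+(A)=f^-(A^*)\quad\text{for every cell }A.
\end{equation}

The graph $G':=G-X^+$ consists of all core edges inside $V'$, so $h(G'_A)\ge0.9\rho n$. The same bound follows for the restriction of $G'$ to each block. Orient each edge of $G'$ in each direction with probability $1/4$, and otherwise leave it unoriented. Whp the in- and outdegree of every vertex, including its edges in $X^+$, now differ by at most $4\sqrt\eta n$. These differences vanish on $W$ and sum to zero on each block. By Proposition~\ref{exp}(iii) and (v), we can complete the orientation so that all in- and outdegrees in $G$ equal $r$. Let $F$ be the resulting orientation of $G'$. Its in- and outdegrees are $r\pm3\sqrt\eta n$, and by Proposition~\ref{exp}(iii) we may assume that $h(F_A)\ge\rho n/10$ for all $A$.

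\step{Step 2: Choosing a small vertex set for each batch.}
Form sets $Q_1,\dots,Q_K$ by putting each vertex of $V'$ independently into a uniformly random selection of $\delta K$ of them. Let $U_j:=Q_j\cup Z_j$. Fix a \emph{first cell} $A$ in each block. If $A\ne A^*$, then counting edges of $F$ shows that $|A\cap V'|=|A^*\cap V'|\pm\eta^{1/3}n$. So whp we can delete at most $2\lambda n$ vertices of $Q_j\setminus Z_j$ in this block from $U_j$ to achieve
$$|(A^*\cap V')\setminus U_j|=|(A\cap V')\setminus U_j|+1 .$$
In each first cell, choose distinct $x,y\in U_j\setminus Z_j$ with $xy\notin E(F)$, and call $xy$ a \emph{fictive edge} of batch $j$. Let $V^+_j$ consist of $V'\setminus U_j$ and these vertices $x$, and let $V_j^-$ consist of $V'\setminus U_j$ and these vertices $y$. Then
\begin{equation}\label{vbal}
|V_j^+\cap A|=|V_j^-\cap A^*|\quad\text{for every cell }A.
\end{equation}

By (L2), each vertex lies in at most $2\delta K$ of the $U_j$. We may assume that $|U_j|\le2\delta n$, that $|U_j\cap U_{j'}|\le2\delta^2n$ for $j\neq j'$, and that all in- and outdegrees in $F[U_j]$ are $\delta r\pm\sqrt\lambda n$. By Lemma~\ref{sample} and Proposition~\ref{exp}(i),(ii), we may also assume that $h(F[U_j]_A)\ge\sigma\delta n/3$ for all $A$.

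Put $p:=\delta^{-3/2}/K$ and $d:=p\delta r$, so that $s_j\le2\sqrt\delta d$. Independently for each $j$, select each edge of $F[U_j]$ with probability $p$. Let $F_j$ consist of the edges selected for $j$ and for no other index. The expected number of edges at a vertex which are selected for both $j$ and another index is at most $p^2\cdot2\delta K\cdot2\delta^2n\le8\sqrt\delta d/\rho$. So by the Chernoff bound and Proposition~\ref{exp}(i),(iii), we may assume the following.
\begin{itemize}
\item[$(\ddagger)$] The restriction of $F_j$ to each block is $(\sigma/4,\delta^{1/3},d)$-good. This remains true after deleting at most $\eta^{1/4}n$ vertices and at most $s_j$ inedges and $s_j$ outedges at each vertex. We may also merge two vertices $u,v$ of one cell, keeping the outedges of $u$ and the inedges of $v$ and discarding any loop.
\end{itemize}

\step{Step 3: Covering $U_j$.}
Consider the colours $c$ of batch $j$ in turn, and use only edges of $F_j$ which are still unused. Add the fictive edges of the batch to $L_c$ as new paths. In each block, pair the final vertices $u$ of paths with the initial vertices $v$ of paths. For $c\le k$, do so along the Euler tour, with the fictive edges inserted as loops. We will join each $u$ to its partner $v$.

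For all but one pair in each block, use a short path through uncovered vertices. Such paths exist by $(\ddagger)$ and Lemma~\ref{ham}(i), since by (L1) fewer than $\eta^{1/4}n$ vertices are covered at any time. Now consider the last pair $u,v$ of a block. If $u$ and $v$ lie in different cells, first extend the path at $u$ by an edge to an uncovered vertex. So we may assume that they lie in the same cell. Merge them, and consider the digraph on the merged vertex and the uncovered vertices of $U_j$ in the block. If the block has two cells, then this digraph has equally many vertices in both. This follows from \eqref{dirbal} and \eqref{vbal}, as all added paths consist of core edges. So Lemma~\ref{ham}(iii) gives a path from $u$ to $v$ through all these uncovered vertices.

We have extended $L_c$ to a $1$-regular digraph $L_c'$ on $U_j\cup W$ which contains the fictive edges. If $c\le k$, then $L'_c$ is a single cycle.

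\step{Step 4: Decomposing the remaining edges.}
Let $F'$ consist of the edges of $F$ which lie in no $L'_c$. The outdegree of $v$ in $F'$ is the sum of the $s_j$ with $v\in V_j^+$, and its indegree is the sum of the $s_j$ with $v\in V^-_j$. At most $3\delta r$ inedges and $3\delta r$ outedges of $F$ were used at each vertex, so $h(F'_A)\ge\rho n/20$. By \eqref{vbal}, we can apply Lemma~\ref{split} to each $F'_A$, with parameters $4\delta$ and $\rho/20$ and with the sets
$$\{u^+:u\in V_j^+\cap A\}\cup\{v^-:v\in V_j^-\cap A^*\}.$$

Fix $j$ and a block, with fictive edge $xy$. Take the edges of this block which were assigned to $j$, and identify $x$ with $y$. This gives an $s_j$-regular block digraph; it has no loop because $xy\notin E(F)$. By Lemma~\ref{ham}(ii), it has a Hamilton decomposition. So these edges form $s_j$ paths from $x$ to $y$, each passing through all vertices of $V'\setminus U_j$ in the block. Give one path to each colour $c$ of the batch, in place of the fictive edge $xy$ in $L'_c$. Doing this for all blocks and batches gives the required $2$-factors.
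\end{proof}

\section{Deciding whether there is a template}\label{sec:alg}

\begin{lemma}\label{decide}
For fixed constants in \eqref{hier}, one can decide in polynomial time whether there is a template.
\end{lemma}

\begin{proof}
In this proof all edges are rigid, and every colour has at most $C$ edges. By Proposition~\ref{euler}, conditions (T1)--(T3) depend on $R_c$ only up to sort-preserving isomorphism. They are also preserved by \emph{detachment}, that is, by splitting a vertex of degree two into two vertices of the same sort.

Let $M$ be a constant with $1/M\ll1/C$. For each type $\tau$, take $M$ vertices which are incident with the most edges of type $\tau$. Call all these vertices \emph{heavy} and the others \emph{light}. Let $\Delta_\tau$ be the largest number of edges of type $\tau$ at a light vertex.

Put two edges into the same \emph{class} if they have the same type and the same set of heavy ends. There are at most $N:=m(mM+1)^2$ classes. A class is a single edge with two heavy ends, a \emph{star} with a heavy centre, or a \emph{free} class with no heavy ends. The \emph{weight} of a free class $Y$ of type $\tau$ is $\max\{|Y|,M\Delta_\tau\}$. The weight of any other class is its size. By the pigeonhole principle, there is a $\Lambda\ge M$, bounded in terms of $M$, such that no weight lies in $(\Lambda,2MN\Lambda]$. Call an edge \emph{special} if its class has weight at most $\Lambda$. There are at most $N\Lambda$ special edges.

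Define a \emph{relaxed template} like a template, except that we check (T1)--(T3) after replacing each light end of each non-special edge by a new vertex of the same sort. By detachment, every template is a relaxed template. In a relaxed template, the conditions for colour $c$ depend only on whether $c\le k$, on the numbers $q_{c,\tau}$, on the special edges of $R_c$, and on how many edges it takes from each other class. There are boundedly many such descriptions. So we can decide whether there is a relaxed template by trying all possibilities for the number of colours of each description.

It remains to turn a relaxed template into a template. A \emph{conflict} is a pair of edges of the same colour, not both special, with a common light end. We activate the special edges first, and then the other classes in increasing order of weight. Each time we remove all conflicts between active edges.

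Suppose that the current class $Y$ has weight $\phi$ and type $\tau$, and that $e\in Y$ is in such a conflict in colour $c$. A light vertex lies in at most $N\Lambda+N+m\phi/M\le2m\phi/M$ active edges. So at most $4Cm\phi/M$ edges have a colour which appears on an active edge at a light end of $e$. Call these edges \emph{bad}.

If $Y$ is a star, let the \emph{partners} of $e$ be the edges of $Y$ whose leaf is not covered by $R_c$. If $Y$ is free, let them be all edges of type $\tau$ with no end covered by $R_c$. There are at least $\phi/4$ partners. This is clear for a star. If $Y$ is free and $\phi=|Y|$, it holds since $R_c$ meets at most $2C\Delta_\tau\le2C\phi/M$ edges of $Y$. If $\phi=M\Delta_\tau$, then the heavy vertices provide at least $(M-2C)(\Delta_\tau-2C)/2\ge\phi/4$ partners.

So some partner $e'$ is neither special nor bad. Exchange the colours of $e$ and $e'$. If $Y$ is a star, no description changes. If $Y$ is free, then in the relaxed sense colour $c$ trades one isolated edge for another of the same type, while the other colour undergoes at most two detachments. So we still have a relaxed template, and there are fewer conflicts between active edges. Eventually no conflicts remain, and then we have a template.
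\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{crit}]
Suppose that $G$ has $k$ edge-disjoint Hamilton cycles. By Petersen's theorem, its other edges can be decomposed into $r-k$ further $2$-factors. All edges outside $X$ are core edges. So the intersections of these $r$ factors with $X$ are balanced, and the first $k$ of them are traversable. The converse follows from Lemmas~\ref{extract}, \ref{loc} and~\ref{extend}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{alg}]
Graphs of bounded order can be handled by exhaustive search. Otherwise, use Lemma~\ref{frame} to find a $(\rho,\eta)$-framework with $\eta\ll\rho$, and compute the objects defined in Section~\ref{setup}. The constants involved come from a finite list which depends only on $\eps$. By the previous proof, $G$ has $k$ edge-disjoint Hamilton cycles if and only if there is a template for $k$. Test this for every $k\le D/2$ using Lemma~\ref{decide}.
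\end{proof}

\begin{proof}[Proof of Corollary~\ref{bip}]
Write $D=2r$, and assume without loss of generality that $\alpha\le1/8$. Let $A,A^*$ be a maximum cut of the given graph $G$. Its defect is at most $\eta n^2$ and every vertex has at least $r$ core edges. If $|S|\le r/2$, then at least $r|S|/2$ core edges leave $S$. If $r/2<|S|\le n/2$, then at least $D|S|-2\eta n^2-|S|^2/2\ge\alpha n|S|/2$ do. So we have an $(\alpha/2,\eta)$-framework with a single block.

We split vertices as in~\cite{II}. Replace each $w\in W$ by two vertices of degrees at most $r/3$ and $r-1$ in $X$, where the first receives all edges at $w$ inside $W$. By Vizing's theorem and the usual equalization of colour classes, the graphs obtained from $G[A]$ and $G[A^*]$ have proper $r$-edge-colourings whose class sizes differ by at most one. Since $e(A)-e(A^*)=r(|A|-|A^*|)$, we can name the colours so that each has exactly $|A|-|A^*|$ more edges in $A$ than in $A^*$. Extend this proper colouring greedily to the $AA^*$-edges inside $W$, and undo the splitting.

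Each colour class is balanced. It has degree at most one outside $W$ and induces a matching on $W$, so it is a linear forest. As there is only one block, it is traversable. Now apply Theorem~\ref{crit} with $k=r$.
\end{proof}

\end{document}
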